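\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Ko}{K^{\circ}}
\newcommand{\Koo}{K^{\circ\circ}}
\newcommand{\Kan}{K_{\mathrm{an}}}
\newcommand{\smn}{S_{m,n}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Definable and subanalytic sets over imperfect fields]{Definable and subanalytic sets over imperfect non-Archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary (32B20); Secondary (03C10), (12J25), (12L05)}

\begin{abstract}
We show that over an arbitrary imperfect non-Archimedean complete field, restricted analytic functions define every countable set and every closed separable set. It follows that over such a field the subanalytic sets are not closed under complementation. Over $\mathbb{F}_q((t))$ the definable sets are exactly the projective sets, and one explicit function, whose theory is undecidable, already defines all of them. We also construct a compact subanalytic subset of $\mathbb{F}_q[[t]]$ whose Poincar\'e series is not rational.
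\end{abstract}

\maketitle

\section{Introduction and Notation}

This paper answers, in the negative, the question of whether the theory of $p$-adic and rigid subanalytic sets extends to all non-Archimedean complete fields, and in particular to the local fields $\Fq((t))$. The main result (Theorem \ref{main}) is that over every {\em imperfect} complete field $K$, all countable subsets and all closed separable subsets of $K^r$ are first order definable from restricted analytic functions. If $K$ has a countable dense subset, this determines the definable sets completely: they are the projective sets of descriptive set theory (Theorem \ref{projective}). We deduce that the complement theorem for subanalytic sets fails over every imperfect complete field (Theorem \ref{complement}). Over $\Fq((t))$ we exhibit one entire function whose restriction to the unit polydisc has an undecidable theory and defines all projective sets (Theorem \ref{onefunction}). We also show that the Poincar\'e series of a compact subanalytic subset of $\Fq[[t]]$ need not be rational (Theorem \ref{poincare}). These results hold in every characteristic $p>0$.

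In \cite{denefvdd} Denef and van den Dries proved that the complement of a subanalytic subset of $\mathbb{Z}_p^r$ is subanalytic, developed a dimension theory for these sets, and proved that their Poincar\'e series are rational. Lipshitz \cite{rigid} proved quantifier elimination over algebraically closed complete fields of any characteristic, and the corresponding dimension theory is due to Lipshitz and Robinson \cite{strat} and Martin \cite{martin}. In \cite{dimtheory} and \cite{parastrat} \c{C}elikler took up the case of an arbitrary complete field. He obtained a full dimension theory for quantifier free definable ($D$-semianalytic) sets in characteristic $0$, and partial results in characteristic $p$. Cluckers and Lipshitz \cite{fas} treated all definable sets over henselian fields of characteristic $0$ with analytic structure. By these works, if $K$ has characteristic $0$ or is algebraically closed, then every infinite definable subset of $K$ has an interior point. A discretely valued field of characteristic $p$ is imperfect. So Theorem \ref{main} shows that, among complete discretely valued fields, this property holds exactly in characteristic $0$.

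Much less was known about $\Fq((t))$. A fixed analytic formula with coefficients in $\mathbb{Z}[[t]]$ behaves as in characteristic $0$ once $p$ is large, by work of van den Dries \cite{vdd}; see Nguyen \cite{nguyen} for rationality theorems in that range. For fixed $p$, the recent survey \cite{survey} lists tame geometry and rationality as open. In the language of valued fields there are positive results on existential formulas, such as those of Anscombe \cite{anscombe} and of Anscombe, Dittmann and Fehm \cite{adf}. In the other direction, Ax observed that $\Fq((t))$ becomes undecidable when a predicate for the powers of $t$ is added. This was sharpened by Pheidas \cite{pheidas} and Gitin \cite{gitin}, and Kartas \cite{kartas} proved related results for a total residue map. There an infinite discrete set is put into the language, whereas here it has to be produced from functions which satisfy the Weierstrass Preparation Theorem. Our results do not decide whether the valued field $\Fq((t))$ itself is decidable, nor whether the Poincar\'e series of the zero set of a polynomial or power series is rational. They also leave aside the perfect fields of characteristic $p$.

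The method is elementary. We use a proper additive subgroup $H$ of $K$, the image of an additive polynomial, modulo which an element is congruent to its $p^2$-th power. Images of this kind were used by Kuhlmann \cite{kuhlmann} to study $\mathbb{F}_p((t))$, and families of Artin--Schreier subgroups were played against chain conditions by Kaplan, Scanlon and Wagner \cite{ksw}. We observe that over an imperfect field there are infinitely many additive subgroups which can be told apart by multiplying with a scalar and reducing modulo $H$. By Newton interpolation all of them can be placed in a single convergent power series. A universal quantifier then turns this series into infinitely many independent conditions, although its coefficients lie in a Noetherian ring.

The paper is arranged as follows. Section 2 constructs $H$ and the independent subgroups, and Section 3 contains the interpolation argument. In Section 4 we prove the main theorem and draw its consequences for dimension theory. In Section 5 we show that an uncountable subanalytic subset of the line contains an analytic arc, and deduce the failure of the complement theorem. Section 6 contains the applications to local fields.

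Throughout, $K$ is a field which is complete for a nontrivial non-Archimedean norm $|\cdot|$. We write
$$\Ko=\{a\in K:|a|\leq 1\},\qquad \Koo=\{a\in K:|a|<1\},$$
and $T_m=K\langle x_1,\dots,x_m\rangle$ for the Tate algebra. The word {\em separable} always has its topological meaning. The set $\NN$ contains $0$. When the exponent is $p$, $P$ or $Q$, the symbols $K^p$, $K^P$, $K^Q$ denote subfields of powers. Other exponents denote Cartesian products.

\begin{defn}\label{kan}
The structure $\Kan$ is the field $K$ with a predicate for $\Ko$ and, for each $m$ and each $g\in T_m$, the function which equals $g$ on $(\Ko)^m$ and $0$ elsewhere. Unless another structure is named, {\em definable} means first order definable in $\Kan$, with parameters.
\end{defn}

The language of \cite{rigid} and \cite{dimtheory} is larger. It contains the rings of separated power series $\smn$, whose members $g(x,\rho)$ are functions on $(\Ko)^m\times(\Koo)^n$ (see Definition 2.1.1 of \cite{RoSPS}). Besides the possibility of permuting and adjoining variables, we need only two of their properties, both immediate from the definition. The first is $T_m\subset\smn$. The second is that $g(x,\varepsilon\rho)\in T_{m+n}$ whenever $g\in\smn$ and $\varepsilon\in\Koo$.

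\begin{defn}\label{suban}
A subset of $(\Ko)^r$ is {\em subanalytic} if it is a finite union of projections, onto the first $r\leq m$ coordinates, of sets of the form
\begin{equation}\label{basic}
Z=\{z\in(\Ko)^m\times(\Koo)^n: g_1(z)=\dots=g_k(z)=0,\ g_0(z)\neq 0\}
\end{equation}
with $g_0,\dots,g_k\in\smn$. It is {\em affinoid subanalytic} if one can take $n=0$ and $g_i\in T_m$ throughout.
\end{defn}

\begin{rem}\label{subanr}
i) The subanalytic sets are the projections of the $D$-semianalytic sets of \cite{dimtheory}. The affinoid subanalytic sets are the analogues of the sets studied in \cite{denefvdd}.

ii) Each of the two classes is closed under finite unions and intersections, products with $\Ko$, permutations of coordinates and coordinate projections.
\end{rem}

From now on $K$ is imperfect of characteristic $p$. We fix
$$t\in\Koo\setminus K^p\qquad\text{and}\qquad Q=p^2.$$
Such a $t$ is obtained by multiplying any element of $K\setminus K^p$ by a small nonzero $p$-th power. When $K=\Fq((t))$ we take $t$ to be the variable.

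\section{Preliminaries}

Here we collect the facts about the additive group of $K$ that will be needed. No analytic functions appear yet.

\begin{lem}\label{norm}
For each power $P$ of $p$ there is a real $\kappa>0$ such that
$$\Big|\sum_{i=0}^{P-1}t^ia_i^P\Big|\geq\kappa\max_i|a_i|^P\qquad\text{for all }a_0,\dots,a_{P-1}\in K.$$
\end{lem}

\begin{proof}
We may assume $P>1$. Since $t\notin K^p$ we have $t^{P/p}\notin K^P$. So the purely inseparable element $t$ has degree $P$ over $K^P$, and $1,t,\dots,t^{P-1}$ are linearly independent over $K^P$. The field $K^P$ is complete, because $|a^P-b^P|=|a-b|^P$. Any two norms on a finite dimensional vector space over a complete field are equivalent (Subsection 2.3.3 of \cite{bgr}), and the inequality follows.
\end{proof}

\begin{defn}\label{test}
Let $H_0$ be the additive group
$$H_0=\{\alpha^Q-\alpha+t\beta^Q+t^{-1}\gamma^Q:\alpha,\beta,\gamma\in K\}.$$
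A {\em test group} is an additive subgroup $H$ of $K$ with $H_0\subset H\neq K$.
\end{defn}

\begin{lem}\label{proper}
The group $H_0$ is a test group. Every test group $H$ contains $\Koo$, is closed in $K$, and satisfies $c^{Q^i}\equiv c\pmod H$ for all $c\in K$ and $i\in\NN$.
\end{lem}

\begin{proof}
Suppose that $\delta\neq 0$ and $t^2\delta^Q=\alpha^Q-\alpha+t\beta^Q+t^{-1}\gamma^Q$. Then
$$t\alpha=\gamma^Q+t\alpha^Q+t^2\beta^Q+t^3(-\delta)^Q.$$
Put $\nu=\max(|\alpha|,|\delta|)$. As $Q\geq4$, Lemma \ref{norm} gives $\nu\geq|t\alpha|\geq\kappa\nu^Q$, whence $|\delta|^{Q-1}\leq\kappa^{-1}$. Therefore $t^2\delta^Q\notin H_0$ when $|\delta|$ is large, and $H_0\neq K$.

If $c\in\Koo$, then $c=\alpha^Q-\alpha$ for $\alpha=-\sum_{i\geq0}c^{Q^i}$. So a test group contains $\Koo$. It is thus an open subgroup, and hence closed. The last assertion follows by iterating $c^Q\equiv c$.
\end{proof}

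For $j\in\NN$ define additive maps $e_j,d_j:K\rightarrow K$ by
$$e_j(b)=(tb^Q)^{Q^j},\qquad d_j(s)=(t^{-1}s^Q)^{Q^j}.$$
If $b\in\Ko$ then $|e_j(b)|\leq|t|^{Q^j}$. Hence $\sum_je_j(b_j)$ converges to an element of $\Koo$ for every sequence $(b_j)$ in $\Ko$. The next lemma says that multiplication by $d_j(s)$ picks out the $j$-th term of such a sum.

\begin{lem}\label{orth}
Let $H$ be a test group, $s\in K$, $j\in\NN$ and $b_0,b_1,\ldots\in\Ko$. Then
$$d_j(s)\sum_{i\geq0}e_i(b_i)\equiv sb_j\pmod H.$$
\end{lem}

\begin{proof}
If $i<j$, then $d_j(s)=\delta^{Q^{i+1}}$ for some $\delta\in K$, and
$$d_j(s)e_i(b_i)=\big(t(\delta b_i)^Q\big)^{Q^i}\equiv t(\delta b_i)^Q\equiv0.$$
If $i>j$, then $e_i(b_i)=\beta^{Q^{j+1}}$ for some $\beta\in K$, and
$$d_j(s)e_i(b_i)=\big(t^{-1}(s\beta)^Q\big)^{Q^j}\equiv t^{-1}(s\beta)^Q\equiv0.$$
Finally $d_j(s)e_j(b_j)=(sb_j)^{Q^{j+1}}\equiv sb_j$. Since $H$ is closed, these congruences can be summed.
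\end{proof}

Over a local field there is a test group of finite index. For $c\in\Fq((t))$ let $[t^n]c$ be the coefficient of $t^n$ in $c$. Put $\tau(c)=\Tr([t^0]c)$, where $\Tr$ is the trace from $\Fq$ to $\mathbb{F}_p$. The following is a form of the decomposition used in \cite{kuhlmann}.

\begin{lem}\label{trace}
Let $K=\Fq((t))$. Then $\ker\tau$ is a test group, and
$$\ker\tau=\Big\{\alpha^p-\alpha+\sum_{i=1}^{p-1}t^i\beta_i^p:\alpha,\beta_1,\dots,\beta_{p-1}\in K\Big\}.$$
\end{lem}

\begin{proof}
We have $\tau(\alpha^p)=\tau(\alpha)$, and $t^i\beta^p$ has no constant term if $p\nmid i$. Hence $\ker\tau$ contains both $H_0$ and the group $H'$ on the right hand side. It is proper because $\Tr\neq0$.

As in Lemma \ref{proper}, $H'$ contains $\Koo$. It contains the constants of trace $0$, as these have the form $a^p-a$ with $a\in\Fq$. It remains to see that $at^{-n}\in H'$ for $a\in\Fq$ and $n\geq1$. If $p\nmid n$, this monomial has the form $t^i\beta^p$ with $0<i<p$. If $p\mid n$, it is congruent to $a^{1/p}t^{-n/p}$ modulo $H'$, and we conclude by induction on $n$.
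\end{proof}

\section{Interpolation}

We now place all the maps $e_j$ in one power series, in such a way that each of them can be recovered from the values of the series.

\begin{defn}\label{nodes}
For a sequence $\xi_0,\xi_1,\dots$ of distinct elements of $\Ko$, put
$$h_j(x)=t^{j^2}\prod_{i<j}(x-\xi_i),$$
so that $h_0=1$. We call $(\xi_j)$ a {\em sequence of nodes} if $|h_i(\xi_j)|\leq|h_i(\xi_i)|$ whenever $i\leq j$.
\end{defn}

\begin{rem}\label{nodesr}
i) The sequence $\xi_j=t^j$ is a sequence of nodes. Indeed $|t^j-t^l|=|t|^l$ for $l<j$, so that
\begin{equation}\label{hzero}
|h_i(t^j)|=|h_i(t^i)|=|h_i(0)|\neq0\qquad\text{for }i\leq j.
\end{equation}

ii) If $\Ko$ is compact, we can instead choose each $\xi_j$ in turn so that $|h_j|$ attains its maximum on $\Ko$ at $\xi_j$. This is again a sequence of nodes. Such sequences are the orderings introduced by Bhargava in \cite{bhargava}.

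iii) Let $a_j\in\Ko[y]$ be polynomials of degree at most $1$. For $R\geq1$, the Gauss norm of radius $R$ of the polynomial $e_j(a_j(y)h_j(x)u)$ is at most $(|t|^{j^2}R^{j+2})^{Q^{j+1}}$, which tends to $0$. So $\sum_je_j(a_j(y)h_j(x)u)$ is an entire function of $(x,u,y)$, and in particular a member of $T_3$. The factor $t^{j^2}$ is included only to make it entire.
\end{rem}

\begin{lem}[Separation Lemma]\label{separation}
Let $H$ be a test group, $(\xi_j)$ a sequence of nodes and $a_0,a_1,\ldots\in\Ko$. Put
$$F(x,u)=\sum_{j\geq0}e_j\big(a_jh_j(x)u\big).$$
Suppose that $d\in K$ satisfies $dF(x,u)\in H$ for all $x,u\in\Ko$. Then $de_j(b)\in H$ for every $j$ and every $b\in K$ with $|b|\leq|a_jh_j(\xi_j)|$.
\end{lem}

\begin{proof}
We use induction on $j$. Write $b=a_jh_j(\xi_j)u$ with $u\in\Ko$. Since $h_i(\xi_j)=0$ for $i>j$, we have
$$de_j(b)=dF(\xi_j,u)-\sum_{i<j}de_i\big(a_ih_i(\xi_j)u\big).$$
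The first term on the right lies in $H$ by assumption. For $i<j$ we have $|a_ih_i(\xi_j)u|\leq|a_ih_i(\xi_i)|$, so the other terms lie in $H$ by the inductive hypothesis.
\end{proof}

\section{Definable Sets}

This section contains the main theorem. The essential step is that one fixed formula defines every nonempty closed separable subset of $\Koo$, as the power series occurring in it varies.

\begin{lem}\label{formula}
Let $c_0,c_1,\ldots\in\Koo$ and let $C$ be the closure of $\{c_j:j\in\NN\}$. Using the nodes $\xi_j=t^j$, put
$$f(x,u,y)=\sum_{j\geq0}e_j\big((y-c_j)h_j(x)u\big)\in T_3.$$
Then an element $y\in\Ko$ belongs to $C$ if and only if
\begin{multline}\label{phi}\tag{$\ast$}
(\forall w\in\Ko\setminus\{0\})\ (\exists z\in\Ko)\ (\exists d\in K)\\
\Big[\,d\cdot f(0,w,1)\notin H_0\ \text{ and }\ (\forall x,u\in\Ko)\ d\cdot f(x,u,y+wz)\in H_0\,\Big].
\end{multline}
\end{lem}

\begin{proof}
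Suppose that $y\in C$, and let $w$ be given. There are $j\in\NN$ and $z\in\Ko$ with $y+wz=c_j$. The element $b=(1-c_j)h_j(0)w$ is not zero and $H_0\neq K$, so there is an $s\in K$ with $sb\notin H_0$. Put $d=d_j(s)$. By Lemma \ref{orth}, for all $x,u\in\Ko$ we have
$$d\cdot f(0,w,1)\equiv sb,\qquad d\cdot f(x,u,c_j)\equiv s(c_j-c_j)h_j(x)u=0\pmod{H_0}.$$
Thus \eqref{phi} holds.

Now suppose that $y\notin C$. Choose $w\neq0$ with $|w|<|y-c_j|$ for all $j$. Let $z\in\Ko$ and $d\in K$ be such that $d\cdot f(x,u,y+wz)\in H_0$ for all $x,u\in\Ko$. We apply Lemma \ref{separation} with $a_j=y+wz-c_j$. Here $|a_j|=|y-c_j|>|w|$, so by \eqref{hzero}
$$|(1-c_j)h_j(0)w|\leq|a_jh_j(t^j)|.$$
Therefore $de_j((1-c_j)h_j(0)w)\in H_0$ for every $j$. As $H_0$ is closed, summing over $j$ gives $d\cdot f(0,w,1)\in H_0$. So \eqref{phi} fails at this $w$.
\end{proof}

\begin{thm}\label{main}
Let $K$ be an imperfect non-Archimedean complete field. Then for every $r$, all countable subsets and all closed separable subsets of $K^r$ are definable in $\Kan$.
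\end{thm}

\begin{proof}
The group $H_0$ is definable, so by Lemma \ref{formula} every compact subset of $\Koo$ is definable.

Next let $Y\subset(\Koo)^k$ be compact, and choose a power $P\geq k$ of $p$. The polynomial map
$$\iota:K^k\rightarrow K,\qquad\iota(y_0,\dots,y_{k-1})=\sum_{i<k}t^iy_i^P$$
is additive, and it is injective by Lemma \ref{norm}. The set $\iota(Y)$ is a compact subset of $\Koo$. Hence $Y=\iota^{-1}(\iota(Y))$ is definable.

Now let $A=\{a_j:j\in\NN\}\subset K^r$. Choose positive integers $n_j$ so large that the points $(t^{n_j},t^{n_j}a_j)$ lie in $(\Koo)^{r+1}$ and tend to the origin. Together with the origin they form a compact set $Y$, and
$$A=\{a\in K^r:(s,sa)\in Y\text{ for some }s\neq0\}.$$
So $A$ is definable. Finally, a closed separable set is the closure of a countable set, and the closure of a definable set is definable.
\end{proof}

For example $\mathbb{F}_p[t]$, $\mathbb{F}_p(t)$ and $\mathbb{F}_p((t))$ are definable subsets of $K$, and every countable structure is isomorphic to a definable one.

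If $K$ is separable, as is $k((t))$ for any countable field $k$, then each $K^r$ is a Polish space and we can say more. Recall that the $\boldsymbol{\Sigma}^1_1$ subsets of $K^r$ are the projections of closed subsets of $K^r\times\NN^{\NN}$. The $\boldsymbol{\Pi}^1_n$ sets are the complements of $\boldsymbol{\Sigma}^1_n$ sets, and the $\boldsymbol{\Sigma}^1_{n+1}$ sets are the projections of $\boldsymbol{\Pi}^1_n$ subsets of $K^r\times\NN^{\NN}$. A set is {\em projective} if it lies in one of these classes. Borel sets are both $\boldsymbol{\Sigma}^1_1$ and $\boldsymbol{\Pi}^1_1$. The projective sets form a Boolean algebra, and a projection of a $\boldsymbol{\Pi}^1_n$ set along any Polish space is $\boldsymbol{\Sigma}^1_{n+1}$. In an uncountable Polish space, no class $\boldsymbol{\Sigma}^1_n$ contains all projective sets. For these facts see Section 37 of \cite{kechris}.

\begin{lem}\label{countproj}
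Let $K$ be separable. Suppose that in some expansion of the valued field $K$, every countable subset of every $K^r$ is definable with parameters. Then so is every projective subset of every $K^r$.
\end{lem}

\begin{proof}
Closed sets are definable, being closures of countable sets. A countable union of closed sets $C_i\subset K^r$ is the projection of the closed set $\bigcup_iC_i\times\{t^{-i}\}$. So $F_\sigma$ sets and $G_\delta$ sets are definable.

The field $K$ contains the Cantor set $\{\sum_i\epsilon_it^i:\epsilon_i\in\{0,1\}\}$. Hence we may identify $\NN^{\NN}$ with a $G_\delta$ subset of $K$. A closed subset of $K^r\times\NN^{\NN}$ is then a $G_\delta$ subset of $K^{r+1}$, so $\boldsymbol{\Sigma}^1_1$ sets are definable. Likewise a $\boldsymbol{\Pi}^1_n$ subset of $K^r\times\NN^{\NN}$ is a $\boldsymbol{\Pi}^1_n$ subset of $K^{r+1}$, and the lemma follows by induction on $n$.
\end{proof}

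\begin{thm}\label{projective}
Let $K$ be imperfect and separable.

i) A subset of $K^r$ is definable in $\Kan$ if and only if it is projective.

ii) For every expansion of $\Kan$ by Borel relations and functions, and for every $n$, some definable subset of $K$ cannot be defined in that expansion by a prenex formula with at most $n$ blocks of quantifiers. In particular no such expansion is model complete.
\end{thm}

\begin{proof}
Projective sets are definable by Theorem \ref{main} and Lemma \ref{countproj}. In any expansion as in (ii), including $\Kan$ itself, quantifier free formulas define Borel sets. So a prenex formula with at most $n$ blocks of quantifiers defines a $\boldsymbol{\Sigma}^1_{n+1}$ set. This completes the proof of (i). It also gives (ii), since some projective subset of $K$ is not $\boldsymbol{\Sigma}^1_{n+1}$.
\end{proof}

\begin{rem}\label{dimr}
i) Part (ii) applies to the expansion by the separated power series, the restricted division functions and the power predicates, which are the symbols used for quantifier elimination in \cite{denefvdd} and \cite{rigid}.

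ii) In \cite{dimtheory}, g-dim $X$ is the largest dimension of a coordinate space in which the projection of $X$ has an interior point, and w-dim $X$ is the largest one in which the projection is somewhere dense. Theorems 6.2 and 6.6 of that paper show that, for $D$-semianalytic sets in characteristic $0$, the two dimensions agree and are additive along projections. Neither statement holds for definable sets over a separable imperfect field. Indeed let $A$ be a countable dense subset of $\Ko$. It is definable, with g-dim $A=0$ and w-dim $A=1$. The set $A\times\Ko$ has one dimensional fibers over a dense subset of $\Ko$, yet g-dim $(A\times\Ko)=1$.
\end{rem}

\section{Subanalytic Sets and Complements}

To deduce the failure of the complement theorem over an arbitrary imperfect $K$, we need a compact set which is not subanalytic. We find one by showing that subanalytic subsets of the line cannot be too thin. By an {\em arc} we mean a set $\gamma(\Ko)$ where $\gamma\in T_1$ is not constant. For an algebraic counterpart of the next lemma see \cite{anscombe}.

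\begin{lem}\label{arc}
An affinoid subanalytic subset of $\Ko$ is finite or contains an arc. A subanalytic subset of $\Ko$ is countable or contains an arc.
\end{lem}

\begin{proof}
The set $(\Koo)^n$ is a countable union of polydiscs $(\varepsilon\Ko)^n$ with $\varepsilon\in\Koo$. So every subanalytic set is a countable union of affinoid subanalytic sets, and the second statement follows from the first.

Let $Z$ be as in \eqref{basic} with $n=0$ and $g_i\in T_m$, and let $\pi$ be the first coordinate. Suppose that $\pi(Z)$ is infinite and contains no arc. Since $T_m$ is Noetherian, we can choose such a $Z\subset(\Ko)^m$ for which the ideal
$$I=\{g\in T_m:g\text{ vanishes on }Z\}$$
is as large as possible. Then $I$ is prime. For if $gg'\in I$ with $g,g'\notin I$, then $Z$ is the union of its intersections with the zero sets of $g$ and $g'$. One of these has infinite projection, and its ideal is strictly larger than $I$. Note also that $Z$ is the set of zeros of $I$ in $(\Ko)^m$ at which $g_0\neq0$.

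Put $A=T_m/I$. Affinoid algebras are excellent by a theorem of Kiehl \cite{kiehl}. In particular the regular locus of the domain $A$ is open, so $A[1/g]$ is regular for some $g\in T_m\setminus I$. Choose $z\in Z$ with $g(z)\neq0$, and let $\mathfrak{m}$ be the maximal ideal of $z$. Then $A_{\mathfrak{m}}$ is a regular local ring, of dimension $l$ say, and it is a quotient of the regular local ring $(T_m)_{\mathfrak{m}}$. By Theorem 14.2 of \cite{matsu}, $I_{\mathfrak{m}}$ is generated by $m-l$ elements of $I$ which are linearly independent in $\mathfrak{m}/\mathfrak{m}^2$. Because $z$ is $K$-rational, this says that their Jacobian matrix has rank $m-l$ at $z$. Near $z$ their zero set coincides with $Z$. By the Implicit Function Theorem (10.8 of \cite{abh}) and a rescaling, there is a map
$$\theta:(\Ko)^l\rightarrow Z,\qquad\theta(0)=z,$$
with components in $T_l$, which identifies the completion of $A_{\mathfrak{m}}$ with $K[[s_1,\dots,s_l]]$.

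If the series $\pi\circ\theta$ were constant, then $x_1-\pi(z)$ would vanish in this completion. The Noetherian domain $A$ embeds in the completion, so we would have $x_1-\pi(z)\in I$ and $\pi(Z)$ would be a point. Hence $\pi\circ\theta$ is not constant. A nonzero member of $T_l$ does not vanish identically on $(\Ko)^l$, so $\pi(\theta(s))\neq\pi(z)$ for some $s\in(\Ko)^l$. Now $\gamma(\lambda)=\pi(\theta(\lambda s))$ defines an arc in $\pi(Z)$, a contradiction.
\end{proof}

\begin{lem}\label{cantor}
The compact set
$$C=\Big\{\sum_{n\geq1}\epsilon_nt^{n!}:\epsilon_n\in\{0,1\}\Big\}\subset\Koo$$
is not subanalytic.
\end{lem}

\begin{proof}
Since $C$ is uncountable, by Lemma \ref{arc} it is enough to show that it contains no arc $\gamma(\Ko)$. Let $a\lambda^k$ be the lowest nonzero term of $\gamma(\lambda)-\gamma(0)$. Then $|\gamma(t^i)-\gamma(0)|=|a||t|^{ki}$ for all large $i$. So the distances between points of an arc include an infinite geometric progression of ratio $|t|^k$. The nonzero distances between points of $C$ are the numbers $|t|^{n!}$, and these include no such progression.
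\end{proof}

\begin{thm}\label{complement}
Let $K$ be an imperfect non-Archimedean complete field. Then for some $r$ there is a subanalytic subset of $(\Ko)^r$ whose complement in $(\Ko)^r$ is not subanalytic. The same holds for affinoid subanalytic sets.
\end{thm}

\begin{proof}
We first rewrite \eqref{phi} so that all variables range over $\Ko$. Since $f(0,w,1)\in\Koo\subset H_0$, any $d$ which witnesses \eqref{phi} has $|d|>1$. So we may write $d=1/s$ with $s\in\Ko\setminus\{0\}$. For $c\in\Ko$, clearing denominators shows that $c/s\in H_0$ if and only if there are $z_0,\dots,z_3\in\Ko$ with $z_0\neq0$ and
$$tcz_0^Q=s\big(tz_1^Q-tz_1z_0^{Q-1}+t^2z_2^Q+z_3^Q\big).$$
Thus the set defined by \eqref{phi} is obtained from zero sets of members of Tate algebras by Boolean operations and coordinate projections within unit polydiscs.

Suppose that one of the two classes were closed under complementation. By Remark \ref{subanr} and Lemma \ref{formula}, it would contain every compact subset of $\Koo$. This contradicts Lemma \ref{cantor}.
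\end{proof}

\section{Applications to Local Fields}

The structure $\Kan$ has uncountably many function symbols, and the proof of Theorem \ref{main} uses a new one for each set. We show first that over a local field a single explicit function suffices. Let
$$\varphi(x,u,y)=\sum_{j\geq0}t^{Q^j}\Big(t^{j^2}u\,\big(y-t^{(j+1)^2}\big)\prod_{i<j}(x-t^i)\Big)^{Q^{j+1}}.$$
This is the series of Lemma \ref{formula} for $c_j=t^{(j+1)^2}$, and it is entire by Remark \ref{nodesr}. Let $K_\varphi$ be the field $K$ with a predicate for $\Ko$, a constant for $t$, and the restriction of $\varphi$ to $(\Ko)^3$.

\begin{thm}\label{onefunction}
i) For every imperfect complete $K$, the structure $K_\varphi$ interprets $(\NN,+,\cdot)$ without parameters. Hence its theory is undecidable.

ii) If $K=\Fq((t))$, then the sets definable with parameters in $K_\varphi$ are exactly the projective sets. In particular every restricted analytic function is definable in $K_\varphi$.
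\end{thm}

\begin{proof}
i) By Lemma \ref{formula} the set $\{0\}\cup\{t^{n^2}:n\geq1\}$ is definable in $K_\varphi$ without parameters, and therefore so is $S=\{t^{n^2}:n\in\NN\}$. By Lagrange's theorem, $t^{\NN}$ is the set of products of four elements of $S$. Identifying $n$ with $t^n$, we have interpreted $(\NN,+)$ together with the set of squares. Now $m=n^2$ if and only if $m$ is a square and the next square is $m+2n+1$. Multiplication is recovered from the identity $(a+b)^2=a^2+2ab+b^2$.

ii) By (i) the set $t^{\mathbb{Z}}$ is definable, and by Lemma \ref{trace} so is $\ker\tau$. For $a\in\Fq$, $c\in K$ and $n\in\mathbb{Z}$ we have
$$[t^n]c=a\quad\Longleftrightarrow\quad\tau\big(b(ct^{-n}-a)\big)=0\text{ for all }b\in\Fq,$$
because the trace form is nondegenerate. So this is a definable relation between $c$ and $t^n$. It follows that each subset $B$ of $\NN$ is definable from the parameter $\sum_{n\in B}t^n$. Using an arithmetic pairing function, each subset of $\NN\times\mathbb{Z}$ is definable as well.

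Let $A=\{a_j:j\in\NN\}\subset K^r$, where $a_j=(a_{j1},\dots,a_{jr})$. For $1\leq i\leq r$ and $a\in\Fq$ put $B_{i,a}=\{(j,n):[t^n]a_{ji}=a\}$. These finitely many sets are definable. A point $y$ lies in $A$ if and only if there is a $j$ such that $[t^n]y_i=a$ whenever $(j,n)\in B_{i,a}$. So every countable set is definable in $K_\varphi$, and by Lemma \ref{countproj} so is every projective set. The converse is contained in Theorem \ref{projective}.
\end{proof}

Our last result concerns subanalytic sets themselves, with no complementation involved. Let $K=\Fq((t))$. Write $\ord$ for the $t$-adic valuation, normalize the norm by $|t|=q^{-1}$, and normalize the Haar measure so that $\Ko$ has measure $1$. For $X\subset\Ko$ let $N_m(X)$ be the cardinality of the image of $X$ in $\Ko/t^m\Ko$. For subanalytic subsets of $\mathbb{Z}_p^r$, the analogues of the series and of the integral below are rational by \cite{denefvdd}.

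\begin{thm}\label{poincare}
For every prime power $q$ there is a compact affinoid subanalytic set $X\subset\Fq[[t]]$ such that $\sum_mN_m(X)T^m$ is not a rational function of $T$, and $\int_X|y|^s\,dy$ is not a rational function of $q^{-s}$.
\end{thm}

\begin{proof}
Choose the nodes $\xi_j$ as in part (ii) of Remark \ref{nodesr}, and put $v_j=\ord h_j(\xi_j)$. Thus $v_0=0$, and $\ord h_j(x)\geq v_j$ for all $x\in\Ko$. Define
$$F(x,u)=\sum_{j\geq0}e_j\big(h_j(x)u\big),\qquad G=\{d\in K:\tau(dF(x,u))=0\text{ for all }x,u\in\Ko\},$$
and
$$X=\{0\}\cup\{y\in\Ko\setminus\{0\}:1/y\notin G\}.$$

An element $c$ has $\tau(c)\neq0$ if and only if $c-a\in\ker\tau$ for some $a\in\Fq$ with $\Tr a\neq0$. So by Lemma \ref{trace}, a nonzero $y\in\Ko$ lies in $X$ if and only if, for one of these finitely many $a$, the equation
$$w^pF(x,u)=y\Big(aw^p+z_0^p-z_0w^{p-1}+\sum_{i=1}^{p-1}t^iz_i^p\Big)$$
has a solution $x,u,w,z_0,\dots,z_{p-1}\in\Ko$ with $w\neq0$. Hence $X$ is affinoid subanalytic.

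Next we compute $G$. By Lemma \ref{separation} with $H=\ker\tau$, if $d\in G$ then $\tau(de_j(b))=0$ for all $j$ and all $b$ with $\ord b\geq v_j$. The converse holds by the choice of the nodes and the continuity of $\tau$. By additivity and continuity it is enough to test the monomials $b=at^k$ with $a\in\Fq$ and $k\geq v_j$. For these $e_j(b)=a^{Q^{j+1}}t^{Q^j(1+Qk)}$, and $a^{Q^{j+1}}$ runs through $\Fq$. Therefore
$$G=\{d\in K:[t^{-n}]d=0\text{ for all }n\in M\},$$
where
$$M=\{Q^j(1+Qk):j\in\NN,\ k\geq v_j\}.$$
So $G$ is an additive group which contains $\Ko$, and $t^{-1}\notin G$ because $1\in M$. In particular $G$ is open. Thus $\Ko\setminus X$ is open and $X$ is compact.

Let $\mu_n$ be the measure of $\{y\in\Ko\setminus X:\ord y=n\}$. If $n\in M$ this set is empty, since $[t^{-n}](1/y)\neq0$ when $\ord y=n$. If $n\notin M$ it is open and contains $t^n$. Hence
$$\{n:\mu_n=0\}=M.$$

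We claim that $M$ is not ultimately periodic. Suppose it has period $L$ from $n_0$ on. Choose $j$ such that $Q^j$ is divisible by the largest power of $p$ dividing $L$. Then $kL\equiv Q^j\pmod{Q^{j+1}}$ for some $k\in\NN$. Choose $n\in M$ with $n\geq n_0$ and $n\equiv Q^j\pmod{Q^{j+1}}$. Then $n+kL\in M$, and its lowest nonzero digit in base $Q$ is $2$. But that digit is $1$ for every member of $M$, which proves the claim.

By the Skolem--Mahler--Lech Theorem \cite{lech}, the indices of the vanishing coefficients of a rational power series over a field of characteristic $0$ form an ultimately periodic set. So $\sum_n\mu_nT^n$ is not rational. The assertion about the integral follows, because
$$\int_X|y|^s\,dy=\sum_{n\geq0}\big((1-q^{-1})q^{-n}-\mu_n\big)q^{-ns}.$$

Finally let $m\geq1$, and let $B=y+t^m\Ko$ be a residue class in $\Ko$. If $0\in B$ then $B$ meets $X$. Otherwise $n=\ord y<m$, and inversion maps $B$ onto $y^{-1}+t^{m-2n}\Ko$. If $2n>m$ this coset is not contained in $G$, since $t^{-1}\notin G$, and so $B$ meets $X$. If $2n\leq m$ then $t^{m-2n}\Ko\subset G$, and $B$ is contained in $X$ or disjoint from it. Counting the classes disjoint from $X$ gives
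$$q^{-m}N_m(X)=1-\sum_{n\leq m/2}\mu_n.$$
Hence $\mu_n=q^{1-2n}N_{2n-1}(X)-q^{-2n}N_{2n}(X)$ for $n\geq1$. If $\sum_mN_m(X)T^m$ were rational, then so would be its even and odd parts, and therefore also $\sum_n\mu_nT^n$. This contradiction completes the proof.
\end{proof}

\end{document}
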